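\documentclass[a4paper, reqno, 12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
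\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\bfs}{\mathbf{s}}
\newcommand{\ox}{\otimes}
\newcommand{\x}{\times}
\newcommand{\st}{\mathrm{st}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Cox}{\operatorname{Cox}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}

\title{Spherical varieties and cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

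\begin{abstract}
The coordinate ring of a factorial affine spherical variety is shown to be an upper cluster algebra whenever it has a Poisson bracket compatible with the standard Poisson--Lie group. We prove a converse for Cox rings of wonderful varieties whose closed orbit has Picard number at least three in each simple factor: a graded cluster structure of full rank with frozen boundary forces such a bracket to exist. Every semisimple group of rank at least three is shown to have a smooth projective spherical variety whose Cox ring has no graded cluster structure at all.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\BC$ throughout.

\subsection{Spherical varieties}

Let $G$ be a connected reductive group with Borel subgroup $B=TU$. A normal $G$-variety is \emph{spherical} if $B$ has a dense orbit in it. Toric varieties, flag varieties, symmetric spaces and normal reductive monoids are all spherical.

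The theory is organized around the \emph{wonderful varieties}. If $M$ is wonderful, the equations $s_1,\dots,s_r$ of its boundary divisors define a flat family
\[
\Spec\Cox(M)\longrightarrow\BC^r .
\]
Brion \cite{Bri07} showed that the equivariant Cox ring of any spherical variety comes from one of these families by base change. For the wonderful compactification of an adjoint group, the family is the Vinberg monoid \cite{Vin95} with its abelianization map.

\subsection{Cluster algebras}

Song and Ye \cite{SY25} proved that the coordinate ring of the Vinberg monoid is an upper cluster algebra in the sense of \cite{FZ02,BFZ05}, with $s_1,\dots,s_r$ among its frozen variables. This extended the case of simply connected groups, due to Qin--Yakimov \cite{QY25} and Oya \cite{Oya25}. Cox rings of flag varieties were treated in \cite{GLS08,Fra24}. Ye \cite{Ye26} settled $SL_n/SO_n$ and symmetric matrices, and expected similar results for other symmetric pairs; see \cite{BS26} for the related geometry.

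Each of these constructions starts from a known seed of a double Bruhat cell or a Schubert cell, and then frames, folds, lifts or compactifies it. They raise the question of which spherical varieties have cluster structures. We show that not all of them do, and that the deciding condition is a Poisson-geometric one.

As in \cite{SY25}, frozen variables need not be invertible. A cluster structure on a Cox ring is \emph{graded} if its cluster variables are homogeneous for the Picard group.

\subsection{Main results}

A Poisson bracket on a $G$-variety will be called \emph{standard} if the action is Poisson for a standard Poisson--Lie structure on $G$ (Definition~\ref{def:standard}).

\begin{thmintro}[Theorem~\ref{thm:spherical}]\label{thm:1}
Let $R$ be the coordinate ring of a factorial affine spherical variety with a standard bracket. Then $R$ is an upper cluster algebra of full rank, compatible with the bracket. The cluster variables are weight vectors, and each $G$-stable prime divisor is defined by a frozen variable.
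\end{thmintro}

This applies to the Cox ring of every smooth projective equivariant compactification of every symmetric space (Corollary~\ref{cor:symmetric}), so it gives a new proof that the Vinberg monoid has a cluster structure. It also covers the Cox ring of $G/H$ whenever $G$ is simple and simply connected and $H$ is connected, reductive and spherical (Corollary~\ref{cor:kramer}). We deduce it from a statement without any sphericity assumption, which lifts cluster structures from $R^U$ to $R$ (Theorem~\ref{thm:transfer}).

The central result of the paper is that the Poisson hypothesis is also necessary, unless the closed orbit is small.

\begin{thmintro}[Theorem~\ref{thm:iff}]\label{thm:2}
Let $G=\prod_jG_j$ be a product of simply connected simple groups, and let $M$ be a wonderful $G$-variety with closed orbit $\prod_j G_j/P_j$. Assume that every $G_j/P_j$ has Picard number at least $3$. The following are equivalent.
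\begin{enumerate}
\item $\Cox(M)$ is a graded upper cluster algebra of full rank in which the boundary divisors are defined by frozen variables.
\item $\Cox(M)$ has a graded standard bracket.
\end{enumerate}
\end{thmintro}

Condition (1) is the conclusion of the theorem of Song and Ye. It asks for no compatibility between the seeds and the group action, not even that cluster variables be weight vectors for $T$. Condition (2) is a quadratic equation on the finite-dimensional space of invariant bivector fields. It fails for the orthogonal Gross--Prasad spaces $(SO_{n+1}\x SO_n)/SO_n$ with $n\ge6$ (Corollary~\ref{cor:GP}). Some hypothesis on the closed orbit is needed (Remark~\ref{rem:small}).

Our last theorem gives examples where the assumptions on the rank and on the boundary can be removed as well.

\begin{thmintro}[Theorem~\ref{thm:none}]\label{thm:3}
Let $G$ be simply connected and semisimple of rank at least $3$. There is a smooth projective spherical $G$-variety whose Cox ring is not a graded upper cluster algebra.
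\end{thmintro}

These varieties compactify $G/N_B(\ker\chi)$, where $\chi$ is a Whittaker character of $U$.

\subsection{Strategy of the proofs}

For Theorem~\ref{thm:1} we attach to the generic point a Lagrangian subalgebra of the double of the Borel subalgebra, following Drinfeld \cite{Dri93}, Lu \cite{Lu97} and Evens--Lu \cite{EL06}. It defines a rational map to a Schubert cell, and this map splits an open subset as the product of the cell and a torus. The splitting is a Poisson form of the local structure theorem \cite{BLV86}, close in spirit to the factorizations of Berenstein and Schmidt \cite{BS17}. It provides log-canonical coordinates, and the exchange relations are then read off from the divisors outside the coordinate torus. This last step follows the picture of Gross, Hacking and Keel \cite{GHK15,HK18}. For Poisson CGL extensions, seeds were extracted from brackets in \cite{GY23,LLM26}.

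For Theorem~\ref{thm:2} we begin with the bracket that Gekhtman, Shapiro and Vainshtein \cite{GSV03} attach to a seed of full rank. Bott's theorem, applied on infinitesimal neighbourhoods of the closed orbit, shows that it differs from an invariant bivector by a solution of the modified classical Yang--Baxter equation. A degeneration argument then shows that this solution is not triangular on any simple factor.

For Theorem~\ref{thm:3} we study the residues of the cluster $2$-form \cite{GSV05}. They produce three nonzero integers, any two of which have opposite signs.

\subsection{Future problems}

We do not classify the wonderful varieties with small closed orbit that have cluster structures, and our negative results say nothing about ungraded seeds. It would also be desirable to quantize Theorem~\ref{thm:1}, and to express its exchange matrices in terms of spherical systems.

\section{Preliminaries}

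\subsection{Cluster algebras}\label{sec:cluster}

A seed $\bfs$ consists of algebraically independent variables $x_1,\dots,x_n$, each mutable or frozen, and a vector $\psi_k\in\BZ^n$ for each mutable $k$. The matrix $(\psi_{kj})$, with $k,j$ mutable, is required to be skew-symmetrizable. The mutation $\mu_k$ replaces $x_k$ by $x_k'$, where
\[
x_kx_k'=x^{[\psi_k]_+}+x^{[-\psi_k]_+}.
\]
Let $\LP(\bfs)=\BC[x_1^{\pm1},\dots,x_n^{\pm1}]$, and let $\CU$ be the intersection of these rings over the mutation class of $\bfs$. For a set $\Sigma$ of frozen indices, $\overline{\CU}^\Sigma$ consists of the elements of $\CU$ whose expansion in one seed, equivalently in all seeds, has no negative power of $x_j$ for $j\in\Sigma$ \cite[Section~2.1]{SY25}. By an \emph{upper cluster algebra} we mean any $\overline{\CU}^\Sigma$. The seed has \emph{full rank} if the $\psi_k$ are linearly independent.

We use three standard facts.
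\begin{itemize}
\item[(C1)] If $\bfs$ has full rank, then $\CU=\LP(\bfs)\cap\bigcap_k\LP(\mu_k\bfs)$ \cite[Corollary~1.9]{BFZ05}.
\item[(C2)] If $\nu\in\BC^n$ is orthogonal to all $\psi_k$, every cluster variable is an eigenvector of the derivation $x_j\mapsto\nu_jx_j$. Hence this derivation preserves $\overline{\CU}^\Sigma$.
\item[(C3)] A seed has full rank if and only if there is a skew-symmetric matrix $\Lambda$ with $\Lambda\psi_k=d_k\mathbf e_k$ and $d_k\ne0$ for all mutable $k$. The bracket $\{x_i,x_j\}=\Lambda_{ij}x_ix_j$ is then \emph{compatible}, that is, log-canonical in every seed \cite{GSV03}. Hence it preserves $\overline{\CU}^\Sigma$.
\end{itemize}

\subsection{Logarithmic forms}

Put $\Omega=\dlog x_1\wedge\dots\wedge\dlog x_n$. A valuation $v$ is \emph{monomial} if $v(\sum c_mx^m)=\min_{c_m\ne0}v(x^m)$ for all Laurent polynomials.

\begin{lem}\label{lem:val}
Let $v$ be a divisorial valuation of $\BC(x_1,\dots,x_n)$.
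\begin{enumerate}
\item Suppose that $v(x_1)>0$ and $v(x_j)=0$ for $j>1$. Let $Z$ be the centre of $v$ in $\Spec\BC[x_2^{\pm1},\dots,x_n^{\pm1}]$, and let $p_1,\dots,p_c$ be regular parameters at its generic point. Then $\ord_v\Omega\ge v(p_1)+\dots+v(p_c)-1$. If $c=0$, then $v$ is monomial.
\item If $\Omega$ has a pole along $v$, then $v$ is monomial.
\end{enumerate}
\end{lem}

\begin{proof}
Complete the $p_i$ to \'etale coordinates $(p,y)$. Up to a unit,
\[
\Omega=p_1\cdots p_c\,\dlog x_1\wedge\dlog p_1\wedge\dots\wedge\dlog p_c\wedge dy,
\]
and a product of forms $\dlog f$ has at most a simple pole. If $c=0$, the residues of $x_2,\dots,x_n$ are algebraically independent, so $v$ is monomial. In (2), some $v(x_j)$ is nonzero, and a monomial change of variables reduces us to (1).
\end{proof}

\subsection{Standard brackets}\label{sec:standard}

Write $\fg=\fn^-\oplus\ft\oplus\fn$ and $\fb=\ft\oplus\fn$. Choose a nondegenerate invariant symmetric form $(\,,)$ on $\fg$. On each simple factor it is a multiple of the Killing form. We require these multiples to have argument in $(-\pi/2,\pi/2]$, which is only a choice of signs. Take root vectors with $(e_\alpha,f_\alpha)=1$ and put
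\[
r_\st=\tfrac12\sum_{\alpha>0}(e_\alpha\ox f_\alpha-f_\alpha\ox e_\alpha)\in\wedge^2\fg .
\]
The Schouten square of $r_\st$ is $\sum_jc_j\phi_j$, where $\phi_j\in\wedge^3\fg_j$ is the Cartan trivector of the $j$-th simple factor. Every tuple of nonzero scalars $c_j$ occurs for a suitable form.

A $G$-algebra is a commutative algebra with a rational action of $G$. We write $\rho$ for the map from $\wedge^\bullet\fg$ to polyvector fields.

\begin{definition}\label{def:standard}
A Poisson bivector $\pi$ on a $G$-variety is \emph{standard} if $\pi-\rho(r_\st)$ is $G$-invariant for some choice of the form.
\end{definition}

Thus a standard bracket exists if and only if there is an invariant bivector field $\pi_0$ with
\begin{equation}\label{eq:quasi}
[\pi_0,\pi_0]+\rho\Big(\sum_jc_j\phi_j\Big)=0,\qquad c_j\neq0\text{ for all }j .
\end{equation}
On homogeneous spaces, such brackets are classified in \cite{Kar00,EL06}.

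\begin{example}\label{eg:brackets}
The following constructions are well known.
\begin{enumerate}
\item If $\rho([r_\st,r_\st])=0$, we may take $\pi_0=0$. This happens on $G/[P,P]$ for $P$ parabolic. It also happens on a symmetric space $G/G^\theta$, for a $\theta$-invariant form.
\item If $L$ is a standard Levi subgroup, the Poisson--Lie bracket of $G$ descends to a standard bracket on $G/[L,L]$. It is invariant under the right action of $L$.
\item Given two $G$-varieties with standard brackets for the same form, their product has a standard bracket. It is obtained by adding a mixed term coming from $\fg\ox\fg$ \cite{LM17}.
\end{enumerate}
\end{example}

Let $\fd=\fg\oplus\ft$, with the form $\langle(x,h),(y,k)\rangle=(x,y)-(h,k)$. Embed $\fb$ by $x\mapsto(x,x_\ft)$ and $\fb^-$ by $y\mapsto(y,-y_\ft)$. These are complementary Lagrangian subalgebras. For a $1$-form $\eta$ on a $G$-variety, let $\mu(\eta)$ be the $\fb^-$-valued function with $\langle\xi,\mu(\eta)\rangle=\eta(\rho\xi)$ for $\xi\in\fb$. For a function $a$ we abbreviate $\mu(da)$ to $\mu(a)$. In terms of an orthonormal basis $h_c$ of $\ft$,
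\[
\mu(a)=\sum_{\alpha>0}(e_\alpha a)f_\alpha+\tfrac12\sum_c(h_ca)h_c .
\]
A standard bracket satisfies
\begin{equation}\label{eq:action}
\xi\{a,b\}=\{\xi a,b\}+\{a,\xi b\}+\langle\xi,[\mu(a),\mu(b)]\rangle,\qquad\xi\in\fb .
\end{equation}
Indeed, $\xi\mapsto\ad_\xi r_\st$ and the cobracket of $\fb$ are cocycles. Both vanish on $\ft$, and for a simple root both send $e_i$ to $\frac12(e_i\ox[e_i,f_i]-[e_i,f_i]\ox e_i)$. In particular $T$ acts by Poisson automorphisms, and the $U$-invariants form a Poisson subalgebra.

\subsection{Wonderful varieties}\label{sec:wonderful}

Let $G$ be semisimple and simply connected. A smooth projective $G$-variety $M$ is \emph{wonderful} if it has an open orbit whose complement is a simple normal crossing divisor, and if the orbit closures are the partial intersections of the boundary components, all of which are nonempty. There is a unique closed orbit $Y=G/P$, with $B$-fixed point $y$.

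For any smooth projective spherical variety $X$, the ring $\Cox(X)$ is finitely generated and factorial, and its units are constant. Its spectrum is spherical under $G\x S$, where $S$ is the torus with character group $\Pic(X)$. The universal $S$-torsor over $X$ is an open subset of the spectrum, with complement of codimension at least two. A \emph{graded standard bracket} on $\Cox(X)$ means a standard bracket for $G\x S$.

We need the following properties of a wonderful variety; see \cite{Bri07} and, for (W3), \cite{BB96}.
\begin{itemize}
\item[(W1)] The ring $\Cox(M)/(s_1,\dots,s_r)$ is a domain.
\item[(W2)] The group of $G$-automorphisms of $M$ is finite.
\item[(W3)] The Lie algebra $\fg$ generates the sheaf of vector fields tangent to the boundary.
\item[(W4)] Every weight of $T$ on $T_y^*M$ is a nonzero, nonnegative combination of simple roots.
\end{itemize}

\section{From Poisson brackets to cluster structures}

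\subsection{Charts and seeds}

\begin{definition}
Let a torus $T$ act rationally on a Poisson domain $A$ by Poisson automorphisms. A \emph{chart} of $A$ is a family of algebraically independent weight vectors $x_1,\dots,x_n\in A$ such that
\begin{enumerate}
\item $A[(x_1\cdots x_n)^{-1}]=\BC[x_1^{\pm1},\dots,x_n^{\pm1}]$;
\item $\{x_i,x_j\}=\Lambda_{ij}x_ix_j$ with $\Lambda_{ij}\in\BC$;
\item the derivations $x_i^{-1}\{x_i,\cdot\}$ and $\rho(\ft)$ span $\bigoplus_j\BC\,x_j\partial/\partial x_j$.
\end{enumerate}
\end{definition}

We refer to (3) as \emph{nondegeneracy}. It says that no nonzero rational $1$-form $\eta$ satisfies both $\pi^\sharp\eta=0$ and $\eta(\rho\ft)=0$. Here $\pi^\sharp(da)=\{a,\cdot\}$.

\begin{prop}\label{prop:seed}
Let $R$ be a finitely generated factorial Poisson algebra with a chart. Then $R$ is an upper cluster algebra of full rank, compatible with the bracket. It has an initial seed consisting of scalar multiples of Laurent monomials in the chart. A prime factor of $x_1\cdots x_n$ that generates a Poisson ideal is associate to a frozen variable.
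\end{prop}

\begin{proof}
Take a basis of $R^\x/\BC^\x$ together with the prime factors of $x_1\cdots x_n$. These form a basis of the units of the Laurent ring modulo $\BC^\x$, hence another chart. So we may assume that each $x_k$ is a unit or a prime of $R$, and that no two of the primes are associate.

Let $2m$ be the rank of $\Lambda$. By nondegeneracy there are $\xi_i\in\ft$ such that $\pi^m\wedge\rho\xi_1\wedge\dots\wedge\rho\xi_{n-2m}$ is a nonzero multiple of $\Omega^{-1}$. This polyvector field is regular. Therefore $\Omega$ has no zeros on the smooth locus of $\Spec R$.

Fix a prime $x_k$, with valuation $v_k$, and apply Lemma~\ref{lem:val}(1). There are two cases. If $c=0$, then $v_k$ is monomial, and we declare $k$ frozen and put it in $\Sigma$. Otherwise $c=1$, and the centre is defined by an irreducible polynomial $p_k$ in the $x_j$, $j\neq k$, with $v_k(p_k)=1$. In this case we declare $k$ mutable. The units are declared frozen.

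Let $k$ be mutable. Put $x_k'=p_k/x_k\in R$ and $R_k=R[x_j^{-1}:j\neq k]$. We claim that
\begin{equation}\label{eq:Rk}
R_k=\BC[x_j^{\pm1}:j\ne k][x_k,x_k'] .
\end{equation}
Call the right side $A_k$. The two rings agree after inverting $x_k$, so it suffices to show that $A_k/(x_k)\to R_k/(x_k)$ is injective. The source is a domain of dimension $n-1$. In the coordinates of Lemma~\ref{lem:val}, $\Omega$ is a unit times $dx_k\wedge dx_k'\wedge dy$. As $\Omega$ does not vanish along $x_k=0$, the functions $x_k',y$ stay algebraically independent there. So the image also has dimension $n-1$, and \eqref{eq:Rk} follows.

The derivations $\rho(\ft)$ and $x_j^{-1}\{x_j,\cdot\}$, $j\neq k$, preserve $R_k$ and its ideal $(x_k)$. Hence they preserve the ideal $(p_k)$ of $\BC[x_j^{\pm1}:j\ne k]$. They are diagonal on monomials, so $p_k$ is a common eigenvector. Thus any difference $\psi$ of two exponents of $p_k$ has $T$-weight zero and satisfies $\Lambda\psi\in\BC\mathbf e_k$. By nondegeneracy, such vectors span at most a line, on which $\Lambda$ is injective. Since $p_k$ is irreducible and is not a monomial, up to a scalar we have
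\[
p_k=x^{[\psi_k]_+}+b_kx^{[-\psi_k]_+},\qquad\Lambda\psi_k=d_k\mathbf e_k,\qquad b_k,d_k\in\BC^\x .
\]
Consequently the $\psi_k$ are linearly independent, and $d_k\psi_{jk}=-d_j\psi_{kj}$. Choose the sign of each $\psi_k$ so that $d_k$ has argument in $(-\pi/2,\pi/2]$. Then $d_j/d_k$ is a positive rational number whenever $\psi_{jk}\neq0$, so $(\psi_{kj})$ is skew-symmetrizable. By linear independence we can rescale the $x_j$ to make every $b_k$ equal to $1$. We obtain a seed $\bfs$ of full rank, compatible with the bracket by (C3).

Since $x_k$ and $x_k'$ are coprime, \eqref{eq:Rk} gives $R_k=\LP(\bfs)\cap\LP(\mu_k\bfs)$. By factoriality and (C1), inverting the frozen variables in $R$ gives $\CU$. The valuations $v_j$, $j\in\Sigma$, are monomial, so $R=\overline{\CU}^\Sigma$.

Finally, if $k$ is mutable, then $\{x_k,x_k'\}\equiv d_kx^{[\psi_k]_+}$ modulo $x_k$. So $(x_k)$ is not a Poisson ideal.
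\end{proof}

\subsection{The Drinfeld map}

Let $R$ be a finitely generated $G$-domain with a standard bracket, and let $\BK$ be its fraction field. A subscript $\BK$ denotes extension of scalars. Define
\[
\CL=\{\xi+\mu(\eta)\mid\xi\in\fb_\BK,\ \eta\in\Omega^1_\BK,\ \rho\xi+\pi^\sharp\eta=0\}\subset\fd_\BK .
\]

\begin{prop}\label{prop:drinfeld}
There is a Borel subalgebra $\fb'\subset\fg_\BK$, with nilradical $\fn'$, such that $\fn'\subset\CL\subset\fb'\oplus\ft_\BK$. For each simple finite-dimensional $\fg$-module $V(\lambda)$, the line of $V(\lambda)_\BK$ killed by $\fn'$ is stable under the operators
\begin{equation}\label{eq:nabla}
\{a,\cdot\}+\mu(a)\quad(a\in\BK),\qquad\rho\xi+\xi\quad(\xi\in\fb).
\end{equation}
The rational map $\varphi:\Spec R\dashrightarrow G/B$ defined by $\fb'$ is $B$-equivariant.
\end{prop}

\begin{proof}
In the Lie algebra $\Der\BK\ltimes\fd_\BK$ consider $\nabla_a=(\{a,\cdot\},\mu(a))$ and $\nabla_\xi=(\rho\xi,\xi)$. By \eqref{eq:action},
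\[
[\nabla_a,\nabla_b]=\nabla_{\{a,b\}},\qquad[\nabla_\xi,\nabla_a]=\nabla_{\xi a}+(\rho\zeta,\zeta),
\]
where $\zeta\in\fb_\BK$ is the $\fb$-component of $[\xi,\mu(a)]$. So the $\BK$-span of these elements is a Lie subalgebra. Its intersection with $\fd_\BK$ is $\CL$. Hence $\CL$ is a subalgebra stable under all $\nabla_a$ and $\nabla_\xi$.

The subspace $\CL$ is isotropic, since $\langle\xi,\mu(\eta)\rangle=-\eta(\pi^\sharp\eta)=0$ on it. Suppose that $\xi'+\beta$ is orthogonal to $\CL$, where $\xi'\in\fb_\BK$ and $\beta\in\fb^-_\BK$. The linear form $(\xi,\eta)\mapsto\langle\xi,\beta\rangle+\eta(\rho\xi')$ vanishes on the kernel of $\rho+\pi^\sharp$. It therefore equals $\eta'\circ(\rho+\pi^\sharp)$ for some $1$-form $\eta'$. Then $\beta=\mu(\eta')$ and $\rho\xi'=-\pi^\sharp\eta'$. Thus $\CL$ is Lagrangian.

Pass to an algebraic closure of $\BK$. If $h$ is the semisimple element of an $\mathfrak{sl}_2$-triple in $\fg$, the Killing forms of the simple factors take nonnegative integer values on $h$, not all zero. By our sign convention $(h,h)\ne0$. So $\CL$ contains no such triple, and it is solvable. It lies in a Borel subalgebra $\fb'\oplus\ft$ of $\fd$, and therefore contains the orthogonal complement $\fn'$.

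The normalizer of $\CL$ contains $\fb'\oplus\ft$, so it is parabolic. Its radical contains $\fn'$, so it equals $\fb'\oplus\ft$. It follows that $\fb'$ and $\fn'$ are defined over $\BK$ and stable under all $\nabla_a$ and $\nabla_\xi$. This gives the stability of the lines. Stability under the operators $\rho\xi+\xi$ says that the graph of $\varphi$ is tangent to the diagonal action of $\fb$. So $\varphi$ is $B$-equivariant.
\end{proof}

\subsection{Lifting charts}

\begin{thm}\label{thm:transfer}
Let $R$ be a finitely generated factorial $G$-algebra with a standard bracket. Every chart of $R^U$ extends to a chart of $R$. In particular, if $R^U$ is an upper cluster algebra with a seed that is a chart, then $R$ is also such an algebra.
\end{thm}

\begin{proof}
Let $z_1,\dots,z_m$ be a chart of $R^U$, and put $f=z_1\cdots z_m$. By equivariance, $\varphi$ maps dominantly to a Schubert cell $BwB/B$. Fix a reduced word $(i_1,\dots,i_l)$ of $w$, and let $w_k$ be the product of its first $k$ reflections. Let $\varepsilon_i:\BC\to U$ be the simple root subgroups, and let $n_i$ be the usual lifts of the simple reflections. The cell has coordinates $t_1,\dots,t_l$, given by
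\[
g=g_1\cdots g_l,\qquad g_k=\varepsilon_{i_k}(t_k)\,n_{i_k}.
\]
They are weight vectors, and we view them in $\BK$ through $\varphi$.

\emph{Step 1: a torus in the cell.} Let $v_\lambda\in V(\lambda)_\BK$ be the image under $g$ of a fixed highest weight vector. For a prefix $u=w_k$, let $(v)_u$ denote the coefficient of that highest weight vector in $\dot u^{-1}v$. Put $\Delta_{u,\lambda}=(v_\lambda)_u$. Then $\Delta_{w,\lambda}=1$. Define
\[
y_k=\Delta_{w_{k-1},\omega_{i_k}},\qquad1\le k\le l .
\]
Since $\dot w_{k-1}^{-1}g_1\cdots g_{k-1}\in U^-$, the function $y_k$ is the principal minor $\Delta^{\omega_{i_k}}(g_k\cdots g_l)$. The minor $\Delta^{\omega_i}$ is invariant under left multiplication by $g_j$ when $i_j\ne i$. Hence
\[
y_k\in\pm t_ky_{k^+}+\BC[t_{k+1},\dots,t_l].
\]
Here $k^+$ is the next position with the same letter, and $y_{k^+}=1$ if there is none. Descending induction gives
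\begin{equation}\label{eq:cell}
\BC[t_1,\dots,t_l][(y_1\cdots y_l)^{-1}]=\BC[y_1^{\pm1},\dots,y_l^{\pm1}].
\end{equation}

\emph{Step 2: the brackets.} The vector $v_\lambda$ spans the line of Proposition~\ref{prop:drinfeld}. From \eqref{eq:nabla} and $\Delta_{w,\lambda}=1$ we find that $\Delta_{u,\lambda}$ has weight $w\lambda-u\lambda$, that $e_\alpha\Delta_{u,\lambda}=-(e_\alpha v_\lambda)_u$, and that
\begin{equation}\label{eq:bracket}
\{a,\Delta_{u,\lambda}\}=-(\mu(a)v_\lambda)_u+(\mu(a)v_\lambda)_w\,\Delta_{u,\lambda}.
\end{equation}
For prefixes $u,u'$ put
\[
E(u',\lambda';u,\lambda)=\sum_{\alpha>0}(e_\alpha v_{\lambda'})_{u'}\,(f_\alpha v_\lambda)_u .
\]
The first factor vanishes if $u'^{-1}\alpha<0$, and the second vanishes if $u^{-1}\alpha>0$. So the sum is zero when $u$ is a prefix of $u'$. The Casimir tensor acts on $v_{\lambda'}\ox v_\lambda$ by the scalar $(\lambda',\lambda)$. This gives
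\[
E(u',\lambda';u,\lambda)+E(u,\lambda;u',\lambda')=\big((\lambda',\lambda)-(u'\lambda',u\lambda)\big)\Delta_{u',\lambda'}\Delta_{u,\lambda}.
\]
Hence $E(u',\lambda';u,\lambda)$ is always a constant multiple of $\Delta_{u',\lambda'}\Delta_{u,\lambda}$. Taking $a=\Delta_{u',\lambda'}$ in \eqref{eq:bracket}, we see that the $y_k$ are log-canonical.

For the $U$-invariant weight vector $z_j$ we have $\mu(z_j)=z_jh_j$ with $h_j\in\ft$. By \eqref{eq:bracket},
\begin{equation}\label{eq:zt}
\{z_j,a\}=z_j\cdot h_ja\qquad\text{for }a\in\BC(y_1,\dots,y_l)=\BC(t_1,\dots,t_l).
\end{equation}
So the whole family $(z,y)$ is log-canonical.

\emph{Step 3: the $t_k$ lie in $R[f^{-1}]$.} The union of the polar divisors of the $t_k$ is $B$-stable. Let $p\in R^U$ be a prime weight vector defining one of its components, say a pole of $t_k$. By \eqref{eq:zt}, $\{z_j,t_k\}/t_k\in R$. This forces $\{z_j,p\}\in pR$, hence $\{z_j,p\}\in pR^U$. By nondegeneracy, the ideal $(p)$ of $\BC[z^{\pm1}]$ is stable under all $z_j\partial/\partial z_j$. So $p$ is invertible in $R[f^{-1}]$.

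\emph{Step 4: the product decomposition.} We first observe that
\begin{equation}\label{eq:vanish}
\mu(\eta)=0\ \text{ and }\ \pi^\sharp\eta\in\rho(\fn_\BK)\quad\Longrightarrow\quad\eta=0 .
\end{equation}
Indeed, $\rho(\fn_\BK)=\Der(\BK/\BK^U)$ by Rosenlicht's theorem, and $\BK^U=\BC(z)$. So $\eta$ is a $\BK$-linear combination of the $\dlog z_j$. It kills $\rho(\ft)$, and $\eta(\{z_j,\cdot\})=-(\pi^\sharp\eta)(z_j)=0$. Nondegeneracy of $z$ now gives $\eta=0$.

If $\xi\in\fn_\BK\cap\fn'$, then $\xi\in\CL$, so $\rho\xi=0$ by \eqref{eq:vanish}. The subspace $\fn_\BK\cap\fn'$ has codimension $l$ in $\fn_\BK$. Thus general $U$-orbits have dimension at most $l$. The group $U_w=U\cap\dot wU^-\dot w^{-1}$ acts simply transitively on the cell. By Step 3 it follows that
\[
R[f^{-1}]=\BC[t_1,\dots,t_l]\ox R[f^{-1}]^{U_w}.
\]
The orbits of $U_w$ already have dimension $l$, so the last factor is $R[f^{-1}]^U=\BC[z^{\pm1}]$. By \eqref{eq:cell}, for large $N$ the elements $z_j$ and $f^Ny_k$ of $R$ satisfy conditions (1) and (2) for a chart.

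\emph{Step 5: nondegeneracy.} Suppose that $\pi^\sharp\eta=0$ and $\eta(\rho\ft)=0$. Then $\mu(\eta)\in\CL\cap\fn^-_\BK\subset\fb'\cap\fn^-_\BK$. This intersection is zero, because a general point of a Schubert cell lies in $U^-B/B$. So $\eta=0$ by \eqref{eq:vanish}.

The last assertion of the theorem follows from Proposition~\ref{prop:seed}.
\end{proof}

\subsection{Spherical varieties}

\begin{thm}\label{thm:spherical}
Let $\Spec R$ be a factorial affine spherical $G$-variety with a standard bracket. Then $R$ is an upper cluster algebra of full rank, compatible with the bracket. The cluster variables are weight vectors, and each $G$-stable prime divisor is defined by a frozen variable.
\end{thm}

\begin{proof}
There are finitely many $B$-stable prime divisors. Their equations, together with a basis of $R^\x/\BC^\x$, freely generate the group of $B$-eigenvectors of $\BK$ modulo scalars. Their weights are linearly independent, and the weight spaces of $R^U$ have dimension at most one. So they form a chart of $R^U$. Theorem~\ref{thm:transfer} and Proposition~\ref{prop:seed} give the cluster structure.

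Let $p$ define a $G$-stable prime divisor. All root vectors kill $p$, so $\rho(r_\st)(dp,\cdot)=0$. Hence the derivation $p^{-1}\{p,\cdot\}$ of $R[p^{-1}]$ commutes with $G$. This ring is multiplicity free, so the derivation preserves the submodule $R$. Thus $(p)$ is a Poisson ideal, and Proposition~\ref{prop:seed} shows that $p$ is frozen.
\end{proof}

\begin{example}
Let $SL_2\x\BC^\x$ act on the symmetric matrices $\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$, with the bracket $\rho(r_\st)$. Then $R^U=\BC[a,s]$, where $s=ac-b^2$. The chart of $R$ is $(a,b,s)$. Only $a$ is mutable, and its exchange relation is $ac=b^2+s$.
\end{example}

\begin{cor}\label{cor:symmetric}
Let $\theta$ be an involution of a simply connected semisimple group $G$, and let $G^\theta\subset H\subset N_G(G^\theta)$. For every smooth projective equivariant compactification $X$ of $G/H$, the ring $\Cox(X)$ is a graded upper cluster algebra of full rank with frozen boundary.
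\end{cor}

\begin{proof}
Decompose $(G,\theta)$ into indecomposable factors. In each factor the fixed group is either semisimple, or a Levi subgroup $L$ with one-dimensional centre. Form $H_1\subset G^\theta$ by replacing $L$ with $[L,L]$ in those factors where $H$ centralizes the connected centre of $L$. In the remaining Levi factors $H$ inverts that centre. So all characters of $H$ are trivial on $H_1$. By Example~\ref{eg:brackets}(1) and (2), $G/H_1$ has a standard bracket invariant under the right action of $H$. It descends to the open orbit $O=(G/H_1\x S)/H$ of $\Spec\Cox(X)$.

The subring $\Cox(X)\subset\BC[O]$ is the sum of the simple submodules $V_\lambda$ on which the boundary valuations are nonnegative. A constituent of $\{V_\lambda,V_{\lambda'}\}$ is a quotient of $V_\lambda\ox V_{\lambda'}$. So its highest weight is $\lambda+\lambda'-\gamma$, where $\gamma$ is a sum of positive roots lying in the weight lattice of $G/H$. On this lattice every invariant valuation is given by an antidominant coweight \cite{Vus90}, and is therefore nonnegative on $-\gamma$. Hence $\Cox(X)$ is closed under the bracket, and Theorem~\ref{thm:spherical} applies.
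\end{proof}

\begin{cor}\label{cor:kramer}
Let $G$ be simple and simply connected, and let $H$ be a connected reductive spherical subgroup. Then the Cox ring $\BC[G/[H,H]]$ of $G/H$ is an upper cluster algebra.
\end{cor}

\begin{proof}
The variety $G/[H,H]$ is affine and factorial, and it is spherical under $G\x H/[H,H]$. We use Kr\"amer's classification \cite{Kra79}. Example~\ref{eg:brackets} covers the cases where $[H,H]$ is a symmetric subgroup or the derived group of a spherical Levi subgroup. Write $Q^n=SO_{n+1}/SO_n$. All but one of the other cases are symmetric spaces of a larger group:
\begin{gather*}
SL_{2n+1}/Sp_{2n}\cong SL_{2n+2}/Sp_{2n+2},\qquad G_2/SL_3\cong Q^6,\qquad\Spin_7/G_2\cong Q^7,\\
\Spin_8/G_2\cong Q^7\x Q^7,\qquad\Spin_9/\Spin_7\cong Q^{15}.
\end{gather*}

The last case is $\Spin_{10}/\Spin_7$. It is the variety of pairs $(v,\sigma)$, with $v\in\BC^{10}$ isotropic and $\sigma$ a half-spinor, such that $\langle\sigma,v\sigma\rangle=1$. Example~\ref{eg:brackets}(1) applies to the isotropic cone. It also applies to the half-spin module $V$, because $\wedge^3V$ and $\Sym^3V$ have no common constituent. The mixed product bracket is invariant under scaling either factor. Inverting $\langle\sigma,v\sigma\rangle$ and taking degree zero in $v$ gives a standard bracket for $\Spin_{10}\x\BC^\x$.
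\end{proof}

\section{From cluster structures to Poisson brackets}

In this section $G=\prod_j G_j$ is semisimple and simply connected, and $M$ is wonderful with closed orbit $Y=G/P=\prod_j G_j/P_j$. We assume that every $G_j/P_j$ has Picard number at least $3$. We put $R=\Cox(M)$, $\fs=\operatorname{Lie}S$ and $\tg=\fg\oplus\fs$.

\subsection{Polyvector fields}

Call a $G$-module \emph{trivial} if $G$ acts on it as the identity.

\begin{lem}\label{lem:bott}
Let $F$ be a finite-dimensional $P$-module. Suppose that every weight of $F$ has nonnegative coefficients on the simple roots outside the Levi subgroup of $P$. Then $H^k(G/P,G\x^PF)$ is trivial for $k\le2$.
\end{lem}

\begin{proof}
Pull back to $G/B$ and filter by line bundles. By Bott's theorem, a constituent $V(\lambda)^*$ of $H^k$ satisfies $w(\lambda+\varrho)-\varrho=-\gamma$, where $\gamma$ is a weight of $F$, $\ell(w)=k$, and $\varrho$ is the Weyl vector. So $\lambda+\gamma$ is a combination of at most two simple roots. Each simple factor has a further simple root outside the Levi subgroup, and the coefficient of $\lambda$ on it is at most zero. A nonzero dominant weight of a simple group has all coefficients positive. Hence $\lambda=0$.
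\end{proof}

Let $\CA$ be the locally free sheaf on $M$ of $S$-invariant vector fields on the universal torsor that are tangent to the boundary. By (W3) there is an exact sequence of $G$-equivariant vector bundles
\[
0\to\CH\to\tg\ox\CO\xrightarrow{\ \rho\ }\CA\to0,
\]
and $\fs$ injects into every fibre of $\CA$.

\begin{prop}\label{prop:poly}
\begin{enumerate}
\item The map $\rho:\tg\to H^0(M,\CA)$ is an isomorphism.
\item Every section of $\wedge^2\CA$ has the form $\rho(r)+\pi_0$, with $r\in\wedge^2\tg$ and $\pi_0$ invariant under $G$.
\item If $\Phi\in\wedge^3\tg$ and $\rho(\Phi)$ is $G$-invariant, then $\Phi$ is $G$-invariant.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y_n$ be the $n$-th infinitesimal neighbourhood of $Y$, and take all cohomology on $Y_n$. The fibre of $\CH$ at $y$ lies in $\operatorname{Lie}P\oplus\fs$. Filter by powers of the ideal of $Y$, and use (W4) and Lemma~\ref{lem:bott}. We find that $H^0(\CO)=\BC$ and
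\begin{equation}\label{eq:trivial}
H^k(\Sym^m\CH)\text{ is trivial for }k\le2\text{ and }m\ge0 .
\end{equation}
In particular $H^0(\CH)$ lies in $\fs$, and so it is zero. Fix $n_0$ such that global sections of $\CA$ and $\wedge^2\CA$ restrict injectively to $Y_{n_0}$.

(1) By \eqref{eq:trivial}, $H^0(\CA)=\fg\oplus H^0(\CA)^G$. Taking $n=n_0$, the same holds on $M$. By (W2), $H^0(M,\CA)^G=\fs$.

(2) Split the Koszul complex of $\wedge^2\CA$ into
\[
0\to\Sym^2\CH\to\tg\ox\CH\to\CK\to0,\qquad0\to\CK\to\wedge^2\tg\ox\CO\to\wedge^2\CA\to0 .
\]
The cokernel of $\wedge^2\tg\to H^0(\wedge^2\CA)$ is the kernel of $H^1(\CK)\to\wedge^2\tg\ox H^1(\CO)$. By \eqref{eq:trivial}, the sum of the nontrivial isotypic components of $H^1(\CK)$ is $\fg\ox H^1(\CH)$. On it the map is $x\ox\kappa\mapsto x\wedge\iota(\kappa)$, where
\[
\iota:H^1(\CH)\to\tg\ox H^1(\CO).
\]
Both cohomology groups here are trivial, so $\iota$ has image in $\fs\ox H^1(\CO)$. The kernel on $\fg\ox H^1(\CH)$ is therefore $\fg\ox\ker\iota$. Moreover $\ker\iota$ is the image of $H^0(\CA)^G$ under the connecting map. Hence
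\begin{equation}\label{eq:Yn}
H^0(\wedge^2\CA)=\rho(\wedge^2\tg)+\rho(\fg)\wedge H^0(\CA)^G+H^0(\wedge^2\CA)^G .
\end{equation}

Next, every $G$-invariant section of $\CA$ on the formal completion along $Y$ is algebraic. Indeed, expand it at $y$ in $T$-homogeneous coordinates and a $T$-homogeneous frame. By (W4) only finitely many terms have weight zero, so the expansion defines a rational section regular at $y$. This section is killed by $\fg$. Its polar locus is thus $G$-stable and misses $Y$, so it is empty. By (1) the section lies in $\fs$.

The spaces $H^0(Y_n,\CA)^G$ are finite dimensional. So for large $n$ their image in $H^0(Y_{n_0},\CA)$ is the image of their inverse limit, which is $\fs$. Restrict \eqref{eq:Yn} from such a $Y_n$ to $Y_{n_0}$. We conclude that every nontrivial isotypic component of $H^0(M,\wedge^2\CA)$ lies in $\rho(\wedge^2\tg)$.

(3) It suffices to show that the kernel of $\wedge^3\tg\to H^0(\wedge^3\CA)$ is trivial. Consider
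\[
\iota':H^1(\Sym^2\CH)\to\tg\ox H^1(\CH).
\]
Its image lies in $\fs\ox H^1(\CH)$. Since $H^0(\CH)=0$, its kernel is $H^0(\CK)$. Thus $H^0(\CK)$ is a trivial submodule of $\wedge^2\tg$ killed by $\rho$. It lies in $\wedge^2\fs$, so it is zero, and $\iota'$ is injective.

Now use the Koszul complex
\[
0\to\Sym^3\CH\to\tg\ox\Sym^2\CH\to\wedge^2\tg\ox\CH\to\wedge^3\tg\ox\CO\to\wedge^3\CA\to0,
\]
and let $\CK'$ be the cokernel of $\Sym^3\CH\to\tg\ox\Sym^2\CH$. The kernel we want is that of $H^1(\CK')\to\wedge^2\tg\ox H^1(\CH)$. By \eqref{eq:trivial}, the nontrivial part of $H^1(\CK')$ is $\fg\ox H^1(\Sym^2\CH)$. On it the map is $x\ox\kappa\mapsto x\wedge\iota'(\kappa)$, which is injective.
\end{proof}

\subsection{Degenerate $r$-matrices}

Suppose that $r\in\wedge^2\tg$ satisfies $[r,r]=\sum_jc_j\phi_j$. Write $\tg=\fg_0\oplus\fg_1$, where $\fg_1$ is the sum of the simple factors with $c_j\ne0$, and $\fg_0$ is the sum of $\fs$ and the other simple factors. Let $\ff(r)$ be the smallest subspace of $\fg_0$ such that $r\in\wedge^2(\ff(r)\oplus\fg_1)$.

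\begin{lem}\label{lem:support}
The subspace $\ff(r)$ is a Lie subalgebra. If it is reductive, then it is abelian.
\end{lem}

\begin{proof}
We use Drinfeld's double of a Lie algebra $\fq$ with an invariant trivector $\Phi$ \cite{Dri90}. It is the quadratic Lie algebra $\fq\oplus\fq^*$ in which $\fq$ is a subalgebra acting on $\fq^*$ by the coadjoint action, and $[\xi,\xi']$ is a fixed multiple of $\Phi(\xi,\xi',\cdot)$ for $\xi,\xi'\in\fq^*$. The equation $[r,r]=\Phi$ says that the graph of $r:\fq^*\to\fq$ is a Lagrangian subalgebra.

For $\fq=\tg$ the double is $(\fg_0\ltimes\fg_0^*)\oplus\fd_1$, where $\fd_1\cong\fg_1\oplus\fg_1$ is semisimple. The image of the graph in $\fg_0$ is $\ff=\ff(r)$, so $\ff$ is a subalgebra.

Assume that $\ff$ is reductive, and take $\fq=\ff\oplus\fg_1$ instead. The graph $\fl\subset(\ff\ltimes\ff^*)\oplus\fd_1$ projects onto $\ff$ and onto $\ff^*$. The ideal $\fm=[\fl,\operatorname{rad}\fl]$ has zero image in $\ff$. It acts as zero on every simple finite-dimensional $\fl$-module, so it is orthogonal to $\fl$ for every trace form. The form on $\fd_1$ is a combination of trace forms, and $\fl$ is isotropic. It follows that the image of $\fm$ in $\ff^*$ is orthogonal to $\ff$, hence zero. So the image of $\fl$ in $\ff\ltimes\ff^*$ is reductive.

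Suppose that $\fk$ is a simple ideal of $\ff$. The image of $\fl$ in $\fk\ltimes\fk^*$ is reductive and projects onto $\fk$, so it meets $\fk^*$ trivially. By Whitehead's lemma it is the graph of $x\mapsto\ad_x^*\xi$ for some $\xi\in\fk^*$. It also projects onto $\fk^*$. This is impossible, because $\xi$ has a nonzero stabilizer.
\end{proof}

\subsection{The characterization}

\begin{thm}\label{thm:iff}
Under the assumptions of this section, $\Cox(M)$ is a graded upper cluster algebra of full rank with frozen boundary if and only if it has a graded standard bracket.
\end{thm}

\begin{proof}
One implication is Theorem~\ref{thm:spherical} for $G\x S$. For the other, fix a seed of such a cluster structure, and let $\pi$ be the bracket on $R$ given by (C3). It is $S$-invariant, and each ideal $(s_i)$ is Poisson. So $\pi$ is a section of $\wedge^2\CA$.

The derivations in (C2) are sections of $\CA$. They commute, act diagonalizably on $R$, and preserve $\pi$. By Proposition~\ref{prop:poly}(1) they form a toral subalgebra $\ft'\subset\tg$. By part (2) we can write $\pi=\rho(r)+\pi_0$, and we may take $r$ to be $\ft'$-invariant. The Jacobi identity reads
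\[
\rho([r,r])+[\pi_0,\pi_0]=0 .
\]
By part (3), $[r,r]$ is $G$-invariant. It has no component in $\wedge^3\fs$, so $[r,r]=\sum_jc_j\phi_j$. In view of \eqref{eq:quasi}, it remains to prove that all $c_j$ are nonzero. Suppose that some $c_j$ vanishes.

Let $R_0=R/(s_1,\dots,s_r)$. It is a Poisson domain by (W1), and its fraction field is that of the torsor $\widehat Y$ over $Y$. The cluster variables $x_a$ other than the $s_i$ give a Laurent polynomial localization of $R_0$. They form a chart for the torus with Lie algebra $\ft'$. To see nondegeneracy, let $\psi$ be an exponent vector of $\ft'$-weight zero. Then $\psi=\sum a_k\psi_k$, so $\Lambda\psi=\sum a_kd_k\mathbf e_k$. This has a nonzero mutable coordinate unless $\psi=0$.

Call an element $r'\in\wedge^2\tg$ \emph{admissible} if it is $\ft'$-invariant, if $[r',r']=[r,r]$, and if $R_0$ contains nonzero elements $\bar x_a$ with the same $\ft'$-weights as the $x_a$ and with
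\[
(\rho(r')+\pi_0)(d\bar x_a,d\bar x_b)=\Lambda_{ab}\bar x_a\bar x_b .
\]
Thus $r$ is admissible. For admissible $r'$, pair the forms $\dlog\bar x_a$ with $\rho(\ft')$ and with the Hamiltonian fields of the $\log\bar x_b$. The result is a constant matrix of rank $\dim R_0$. Therefore
\begin{equation}\label{eq:span}
\rho(\ft')\text{ and the Hamiltonian fields of }\rho(r')+\pi_0\text{ span }\Der\BC(\widehat Y).
\end{equation}

Let $\lambda$ be a cocharacter of $G$ centralizing $\ft'$. If $r'$ is admissible and $\lim_{t\to0}\lambda(t)r'$ exists, then the limit is admissible. Indeed, one replaces each $\bar x_a$ by its component of lowest $\lambda$-weight.

Let $\ft'_0$ be the projection of $\ft'$ to $\fg_0$. It normalizes $\ff(r')$. Choose an admissible $r'$ and a Levi subalgebra $\fm\subset\fg_0$ containing $\ff(r')+\ft_0'$, with $\dim\fm$ minimal. Then $\ff(r')+\ft'_0$ lies in no proper parabolic subalgebra of $\fm$. Otherwise, we could take a Levi factor of that parabolic containing $\ft'_0$, and pass to the limit along a cocharacter defining the pair.

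By the Borel--Tits theorem, the algebraic hull of $\ff(r')+\ft_0'$ is therefore the Lie algebra of a reductive group. Its ideal $\ff(r')$ is reductive, hence abelian by Lemma~\ref{lem:support}, hence central. So $\ff(r')+\ft_0'$ lies in a Cartan subalgebra of $\fg_0$.

Take $j$ with $c_j=0$. Since $P_j$ is proper and not maximal, $\dim G_j/P_j$ exceeds the rank of $G_j$. So there is a nonconstant rational function $z$ on $G_j/P_j$ killed by this Cartan subalgebra. On $\widehat Y$, the form $dz$ is killed by $\rho(\ft')$ and by $\rho(r')$. It is killed by $\pi_0$ as well. Indeed, the weights of $T_yY$ are negative roots, so an invariant bivector on $\widehat Y$ is tangent to the fibres over $Y$. This contradicts \eqref{eq:span}.
\end{proof}

\begin{cor}\label{cor:GP}
Let $n\ge6$, let $G=\Spin_{n+1}\x\Spin_n$, and let $H$ be the diagonal $\Spin_n$. Let $M$ be the wonderful compactification of $G/N_G(H)$ \cite{Kno96}. Then $\Cox(M)$ has no graded cluster structure of full rank with frozen boundary.
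\end{cor}

\begin{proof}
We have $\dim G/H=\dim B$, so the closed orbit is $G/B$ and Theorem~\ref{thm:iff} applies. As an $H$-module, the tangent space of the open orbit of $\Spec\Cox(M)$ is $\mathfrak{so}_n\oplus\BC^n\oplus\fs$. Its invariant bivectors lie in $\wedge^2\fs$, so $[\pi_0,\pi_0]=0$ for every invariant $\pi_0$. But the image of $c_1\phi_1+c_2\phi_2$ has a nonzero component in $\mathfrak{so}_n\ox\wedge^2\BC^n$ whenever $c_1\neq0$. So \eqref{eq:quasi} has no solution.
\end{proof}

\begin{rem}\label{rem:small}
The space $\BP^7$ is wonderful under $\Spin_7$, and its closed orbit is a quadric. It also compactifies a symmetric space of $\Spin_8$, so its Cox ring has a cluster structure as in Corollary~\ref{cor:symmetric}. For $\Spin_7$ the generic isotropy algebra is $\fg_2$. There is no invariant bivector, and the Cartan trivector acts nontrivially because $(\mathfrak{so}_7,\fg_2)$ is not a symmetric pair. So the hypothesis on the closed orbit cannot be dropped.
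\end{rem}

\section{Spherical varieties without cluster structures}

\subsection{The Whittaker varieties}

Let $G$ be semisimple and simply connected, and choose simple roots $\alpha_1,\dots,\alpha_n$ with $n\ge3$. Let $\chi_i:U\to\BC$ be the additive character attached to $\alpha_i$. Let $W$ be the $B$-module with coordinates $t,u_1,\dots,u_n$ defined as follows. The group $U$ fixes the $u_i$ and acts by $t\mapsto t+\sum_i\chi_iu_i$. The torus $T$ fixes $t$ and multiplies $u_i$ by $\alpha_i^{-1}$. Put
\[
M=G\x^B\BP(W).
\]
This is a wonderful variety with boundary divisors $\{u_i=0\}$. Its generic stabilizer is $N_B(\ker\chi)$, where $\chi=\sum_i\chi_i$. Its Cox ring is $\BC[G\x^UW]$.

For each $i$, consider the monomial valuation in $u_1,\dots,u_n$ with value $4$ on $u_i$ and value $1$ on the other $u_j$. Let $X\to M$ be a sequence of blow-ups along boundary strata that extracts these $n$ valuations. Then $X$ is smooth, projective and spherical.

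\begin{thm}\label{thm:none}
The ring $\Cox(X)$ is not a graded upper cluster algebra. The ring $\Cox(M)$ is not a graded upper cluster algebra with frozen boundary.
\end{thm}

\begin{example}
Let $G=SL_2^n$, and let $(a_i,b_i)$ be the first column of the $i$-th factor. Then $\Cox(M)$ contains elements $F_0,F_1,\dots,F_n$ with
\[
a_iF_i=b_iF_0+u_i\prod_{j\ne i}a_j .
\]
These are binomial exchange relations for the $a_i$, of the kind attached to a complete graph by Lam and Pylyavskyy \cite{LP16}. No choice of signs makes their matrix skew-symmetrizable when $n\ge3$. The proof below finds the same obstruction in an arbitrary graded seed.
\end{example}

\subsection{Factorial upper cluster algebras}

Given a seed, choose positive integers $\delta_k$ and an integral skew-symmetric matrix $(b_{ij})$ whose $k$-th row is $\delta_k\psi_k$ for each mutable $k$. Following \cite{GSV05}, put
\[
\omega=\sum_{i<j}b_{ij}\dlog x_i\wedge\dlog x_j .
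\]
The first part of the next lemma is adapted from \cite{GLS13}.

\begin{lem}\label{lem:factorial}
Let $R$ be a finitely generated factorial upper cluster algebra with $R^\x=\BC^\x$.
\begin{enumerate}
\item The variables of a seed are pairwise non-associate primes. The vectors $\psi_k$ are nonzero and pairwise non-proportional.
\item On the smooth locus of $\Spec R$, the form $\Omega$ has simple poles along the frozen divisors and no other zeros or poles. The form $\omega$ is regular away from the frozen divisors.
\end{enumerate}
\end{lem}

\begin{proof}
No frozen variable is inverted. Also $\psi_k\ne0$, since otherwise $x_kx_k'=2$. A factor of $x_j$ in $R$ is a Laurent monomial. Its frozen exponents are nonnegative by definition. Its mutable exponents are nonnegative because the $k$-th exchange binomial is not a unit of $\LP(\mu_k\bfs)$. So $x_j$ is irreducible.

In particular $x_k'$ is prime, so the $k$-th exchange binomial is irreducible in $\LP(\bfs)$. Hence $\psi_k$ is primitive. If $\psi_j=\pm\psi_k$ with $j\ne k$, then $x_jx_j'=x_kx_k'$. This is impossible, since $x_j$ is associate to neither $x_k$ nor $x_k'$.

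For (2), inverting the mutable variables of a seed gives a ring that is polynomial in the frozen variables and Laurent in the others. By (1), every prime divisor meets the resulting open set for the initial seed or for an adjacent one. Under mutation $\Omega$ changes sign. The form $\omega$ keeps constant coefficients in the logarithmic differentials, because $\dlog(1+x^{\psi_k})\wedge\dlog x^{\psi_k}=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:none}}

Let $R$ be either ring, and suppose that it has a cluster structure of the excluded kind. Inverting the boundary equations in $R$ gives $\Cox(M)[u^{-1}][e^{\pm1}]$. Here $e$ stands for the equations of the exceptional divisors, and is absent in the case of $M$.

\emph{Step 1: the volume form.} The form $\Omega$ is $S$-invariant and has no zeros. So its inverse descends to an anticanonical section. Write $\mathrm{vol}$ for the invariant volume form of $G/U$. In local trivializations of $G\x^UW$ we get
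\[
\Omega=F^{-1}\,\mathrm{vol}\wedge dt\wedge du_1\wedge\dots\wedge du_n\wedge\dlog e,
\]
where $F\in\Cox(M)$ is homogeneous, of degree $n+1$ in $(t,u)$.

We claim that each $u_i$ divides $F$. For $M$ this holds because $u_i$ is frozen. For $X$, suppose that a monomial of $F$ omits $u_i$. The $i$-th extracted valuation has value at most $n+1$ on this monomial, and value $n+3$ on $u_1\cdots u_n$. Then $\Omega$ vanishes along the corresponding divisor, a contradiction. Thus
\[
F=u_1\cdots u_nL,\qquad L=\tau t+\sum_i\tau_iu_i,
\]
with $\tau,\tau_i\in\BC[G]$. Invariance under $U$ means that
\begin{equation}\label{eq:tau}
\tau(gg')=\tau(g),\qquad\tau_i(gg')=\tau_i(g)+\chi_i(g')\tau(g),\qquad g'\in U .
\end{equation}
Every frozen variable is a boundary equation or a prime factor of $L$.

We have $\tau\neq0$, since otherwise $\Omega$ would have a double pole at $t=\infty$. Let $\BT$ be the torus with coordinates $L,u,e$. Then $\Spec R$ is birational to $G/U\x\BT$, and the two share the open set $\{\tau\ne0\}\x\BT$. On it,
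\[
\Omega=\tau^{-1}\mathrm{vol}\wedge\dlog L\wedge\dlog u\wedge\dlog e .
\]
Since $\Omega$ has at most simple poles on every model, the pair $(G/U,\operatorname{div}\tau)$ is log canonical. So $\operatorname{div}\tau$ is reduced, and it has normal crossings at every codimension two point of $G/U$. It descends to $G/B$, because $\tau$ is homogeneous.

By \eqref{eq:tau}, each $\tau_i$ is a well-defined regular function on $\{\tau=0\}\subset G/U$. Call a component $C$ of this divisor \emph{active for $i$} if $\tau_i|_C\ne0$.

\emph{Step 2: active components exist.} Let $P^{(i)}$ be the minimal parabolic subgroup of $\alpha_i$. We claim that some component $C_i$ dominating $G/P^{(i)}$ is active for $i$. A general fibre $gP^{(i)}/B$ meets $\operatorname{div}\tau$ transversally, and only in such dominating components. If none of them were active for $i$, then $\tau_i/\tau$ would be regular on the coset $g\,SL_2$ of the subgroup attached to $\alpha_i$. By \eqref{eq:tau}, its derivative along $e_i$ would be the constant $1$. This is impossible, since the constants form a direct summand of $\BC[SL_2]$.

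\emph{Step 3: the residue of $\omega$ along an active component is nonzero.} Let $C$ be active for some index, and let $v$ be the valuation of $C\x\BT$. Let $\CO_C$ be the local ring of $G/U$ at $C$, and trivialize $G\to G/U$ over it. Put $p=L-\sum_i\tau_iu_i$ and
\begin{equation}\label{eq:local}
A=\CO_C[\BT][t]/(\tau t-p).
\end{equation}
This is the localization of $R$ at the boundary equations, at $L$, and at the functions on $G/U$ that do not vanish on $C$.

The function $L$ has one prime factor of degree one in $(t,u)$. Its other prime factors lie in $\BC[G/U]$, and they do not vanish on $C$ because $C$ is active. As $v(L)=0$, the valuation $v$ is zero on every frozen variable. So $A$ is a localization of $\CU$ at elements of valuation zero.

By Lemma~\ref{lem:val}(2), $v$ is monomial in the seed. Put $\nu_j=v(x_j)$. Suppose that the residue of $\omega$ along $v$ vanishes. Then $\nu$ lies in the kernel of $(b_{ij})$, which means that
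\[
\sum_{k\text{ mutable}}\nu_k\delta_k\psi_k=0,\qquad\langle\nu,\psi_k\rangle=0\ \text{ for all mutable }k .
\]
By Lemma~\ref{lem:factorial}(1), at least three of the $\nu_k$ are nonzero. So there are distinct mutable $j,k$ such that $\nu_j$ and $\nu_k$ have the same sign.

Every element of $A$ of positive valuation lies in $\tau\CO_C[\BT]$. Also $\tau$ is not a unit of $A$, because $p|_C$ is not a unit of $\BC(C)[\BT]$. Since $x_j$ and $x_k$ are coprime, the common sign is not positive.

Suppose that it is negative. By (C2), $\nu$ defines a grading of $\CU$. So the associated graded ring $\operatorname{gr}_v\CU$ is isomorphic to $\CU$, and the initial forms of $x_j$ and $x_k$ are coprime in it. They stay coprime in the localization $\operatorname{gr}_vA$. On the other hand, take $a\in A$ with $v(a)=-N<0$. Using $\tau t=p$, we can write $a=\sum_{m\le N}a_mt^m$ with $a_m\in\CO_C[\BT]$ and $v(a_N)=0$. So the initial form of $t$ divides that of $a$. The initial form of $t$ is not a unit, again because $p|_C$ is not one. Applying this to $x_j$ and $x_k$ gives a contradiction.

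\emph{Step 4: computation of the residue.} Keep $C$ as in Step 3. The residue of $\omega$ along $C\x\BT$ is $\dlog h_C$, where $h_C$ is a product of tame symbols. It is regular on $C^\circ\x\BT$, where $C^\circ$ is the set of points of $C$ at which $\operatorname{div}\tau$ is smooth. Hence $h_C$ is the product of a rational function on $C$ and a monomial in $L,u,e$. Let $a_C\in\BZ$ be the exponent of $L$.

The divisor $\{\tau=0\}$ of $\Spec A$ is not frozen, so $\omega$ is regular along it. By \eqref{eq:local}, this divisor dominates the hypersurface $Z=\{p=0\}$ of $C\x\BT$. The residue of $\omega$ along it is the pullback of $\dlog h_C|_Z$. So $h_C$ becomes constant after substituting $L=\sum_i\tau_iu_i$.

If $a_C=0$, then $h_C$ is itself constant, contrary to Step 3. So $a_C\ne0$, and $\sum_i\tau_i|_C\,u_i$ must be a monomial in $u$. Thus $C$ is active for exactly one index $i$, and up to a constant factor
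\[
h_C=\Big(\frac{L}{\tau_iu_i}\Big)^{a_C}.
\]

\emph{Step 5: the signs.} By Step 4, the components $C_1,C_2,C_3$ of Step 2 are distinct. Any two of them meet. Indeed, the class of $C_i$ on $G/B$ is a nonnegative combination of the Schubert divisor classes $\sigma_k$, with positive coefficient on $\sigma_i$. By Chevalley's formula, every product $\sigma_k\sigma_l$ is a nonnegative combination of Schubert classes, and $\sigma_i\sigma_j\ne0$ for $i\neq j$.

Let $\Gamma$ be a component of $C_i\cap C_j$. The divisor of $\tau$ has normal crossings at the generic point of $\Gamma$. So the two iterated residues of $\omega$ along $\Gamma\x\BT$ are opposite, that is,
\[
a_{C_i}\ord_\Gamma(\tau_i|_{C_i})=-a_{C_j}\ord_\Gamma(\tau_j|_{C_j}).
\]
Both orders are positive, because $\tau_i$ vanishes on $C_j$ and $\tau_j$ vanishes on $C_i$. Hence any two of the nonzero integers $a_{C_1},a_{C_2},a_{C_3}$ have opposite signs. This contradiction proves the theorem. \qed

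\end{document}
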